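\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\hfg}{\widehat{\fg}}
\newcommand{\hfn}{\widehat{\fn}}
\newcommand{\hR}{\widehat R}
\newcommand{\hW}{\widehat W}
\newcommand{\tU}{\widetilde U}
\newcommand{\DK}{\mathbb K}
\newcommand{\DZ}{\mathbb Z}
\newcommand{\DQ}{\mathbb Q}
\newcommand{\DC}{\mathbb C}
\newcommand{\DV}{\mathbb V}
\newcommand{\CB}{\mathcal B}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\CU}{\mathcal U}
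\newcommand{\CW}{\mathcal W}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\sS}{\mathsf S}
\newcommand{\sN}{\mathsf N}
\newcommand{\ol}{\overline}
\newcommand{\re}{\mathrm{re}}
\newcommand{\univ}{\mathrm{univ}}
\DeclareMathOperator{\cha}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Critical level characters in characteristic $p$]{A character formula for critical level representations of affine Kac--Moody algebras in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study integrable representations of an affine Kac--Moody algebra in characteristic $p$ at the levels that are critical modulo $p$. For every simply laced type with Coxeter number $h$ and every $p\ge 13h$ we determine the characters of all simple modules of level $p-h$, and we prove that the restricted category at this level is semisimple. For all untwisted types and all critical levels we find, inside the Feigin--Frenkel center, a polynomial algebra with an explicit Hilbert series that acts faithfully on a given Weyl module. The proofs use Gaudin models with colliding points and a $p$-adic determinant formula.
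\end{abstract}

\maketitle

\section{Introduction}

At the critical level $-h^\vee$ the completed enveloping algebra of an affine Kac--Moody algebra $\hfg$ has a large center. Arakawa and Fiebig \cite{AF12} studied the \emph{restricted} modules, on which the central elements of non-zero degree vanish, and proved a linkage principle and a block decomposition for them. Their goal was the simple characters, and their guide was Lusztig's expectation that the critical level resembles modular representation theory. In this paper we take up the same questions when the ground field itself has characteristic $p>0$.

The critical level then becomes a residue class modulo $p$. In particular, the center acts on the \emph{integrable} modules of level $p-h^\vee$, $2p-h^\vee$, and so on. Few simple characters of $\hfg$ in characteristic $p$ appear in the literature. Level one was treated with vertex operators in \cite{DKK89,CJ01,BK02}. Mathieu \cite{Mat96} computed the simple character of highest weight $(p-1)\rho$ and found that the Steinberg module is reducible. Lai \cite{Lai16} constructed homomorphisms between Weyl modules and conjectured a strong linkage principle. The center in characteristic $p$ is studied in \cite{AW16,ATV23} at the critical level and in \cite{DL26} at the other levels.

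Our main result (Theorem \ref{thm-main}) gives all simple characters at the first critical level in the simply laced types. Let $h$ be the Coxeter number, and suppose that $p\ge 3h$ in type $A$, $p\ge 5h$ in type $D$, and $p\ge 7h$, $9h$, $13h$ in types $E_6$, $E_7$, $E_8$. Put $q=e^{-\delta}$. We prove that for every dominant weight $\lambda$ of level $p-h$
\begin{equation}\label{eq-main}
\cha L(\lambda)=\frac{\sum_{w\in\hW}(-1)^{l(w)}e^{w(\lambda+\rho)-\rho}}
{\prod_{\alpha\in\hR^{+,\re}}(1-e^{-\alpha})\ \prod_{\alpha\in\hR^+}\bigl(1-q^{(\lambda+\rho,\alpha)}\bigr)^{\mult\alpha}} .
\end{equation}
The Weyl module is free over a polynomial quotient of the center, its restricted quotient is simple, and the restricted integrable modules of this level are completely reducible. In characteristic zero, Arakawa \cite{Ara07} obtained a formula of the same shape for the $\fg$-integrable critical modules, and Frenkel and Gaitsgory \cite{FG07} proved the corresponding freeness theorem. There the sum runs over the finite Weyl group and the second product over the finite positive roots. In characteristic $p$ both become affine, and the multiplicities in a Weyl module are given by products of Rogers--Ramanujan type.

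The main step holds in all untwisted types and at all critical levels (Theorem \ref{thm-indep}). It says that certain elements of the center act algebraically independently on a Weyl module. In characteristic zero one could prove such a statement by differentiating along the Poisson structure of the center. In characteristic $p$ this does not rule out a relation $f^p=0$. We rule it out by constructing many characters of the center that factor through the Weyl module. They come from the Gaudin model of Feigin, Frenkel and Reshetikhin \cite{FFR94} with pairs of colliding points. The limit of such a collision is an irregular Gaudin model, as in \cite{FFT10}. No realization of a particular type is used, so the types $D$ and $E$ need no separate treatment.

To see that there are no further composition factors we compute the determinant of the contravariant form, following Jantzen's strategy \cite[II.8]{Jan03}. We use the Laplace operator of Garland and Lepowsky \cite{GL76} and Euler characteristics of torsion modules, which were related to Jantzen's formula by Kulkarni \cite{Kul06}. We also pair thick with thin Demazure modules, an idea that is used in characteristic zero in \cite{CK18}. Dividing central elements by the distance from the critical level, which here is $p$, goes back to Hayashi \cite{Hay88}.

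We do not determine the simple characters in the non-simply laced types or at the higher critical levels. There we only obtain a lower bound for multiplicities. The bound on $p$ comes from our method and is probably not optimal.

\section{Affine Kac--Moody algebras and their Weyl modules}

This section fixes the notation and collects the standard facts that we need.

\subsection{Affine Kac--Moody algebras}

Let $\fg=\fn^-\oplus\fh\oplus\fn^+$ be a simple Lie algebra of rank $r$ with a Chevalley basis. We write $R\supset R^+$ for its roots, $\theta$ for the highest root, $W$ for the Weyl group, and $Q\subset P$ for the root and weight lattices. Let $d_1\le\dots\le d_r=h$ be the degrees of $W$. Then $\sum_j(2d_j-1)=r+|R|$.

Let $\hfg=\fg[t,t^{-1}]\oplus\DC K\oplus\DC D$ be the affine Kac--Moody algebra, with the invariant form normalized by $(\theta,\theta)=2$. We put $x(n)=x\otimes t^n$. We denote by $e_i,f_i$ $(0\le i\le r)$ the Chevalley generators, by $\hR^+\supset\hR^{+,\re}$ the positive and the positive real roots, by $\hW$ the Weyl group, and by $\delta$ and $\rho$ the basic imaginary root and a Weyl vector. All weights are integral. For a weight $\lambda$ we write $\ol\lambda$ for its restriction to $\fh$ and $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. We set
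\[
q=e^{-\delta},\qquad \Delta=\prod_{\alpha\in\hR^+}(1-e^{-\alpha})^{\mult\alpha},
\]
and we write $[F]_\eta$ for the coefficient of $e^\eta$ in a series $F$.

\subsection{The characteristic}\label{sec-char}

Let $\gamma^\vee$ be the highest coroot of $R$ and let $b$ be its largest coefficient with respect to the simple coroots, so $b\le 6$. \emph{Throughout the paper $p$ is a prime with}
\[
p\ge(2b+1)h .
\]
In particular $p>2h$, $p>3$, and $p$ does not divide $|P/Q|$. We put $A=\DZ_p$ and $\DK=\ol{\mathbb F}_p$, and we write $\nu_p$ for the $p$-adic valuation. Objects without a subscript are taken over $\DK$. A weight is \emph{critical} if its level is congruent to $-h^\vee$ modulo $p$.

Let $G$ be the simply connected group with Lie algebra $\fg$, and let $E(\mu)$ be its Weyl module of highest weight $\mu$. We use the following facts (see \cite{Jan03,Jan98,Ric17}). The algebra $S(\fg)^G$ is polynomial with generators of degrees $d_j$. The Harish-Chandra map identifies $U(\fg)^G$ with the invariants of the dot action of $W$ on $S(\fh)$. For the Kostant slice $\Sigma\subset\fg$ the map $G\times\Sigma\to\fg$ is smooth.

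We call a dominant $\mu\in P$ \emph{small} if $\langle\mu+\ol\rho,\gamma^\vee\rangle<p$. A $G$-module whose dominant weights are all small is semisimple. Two small weights that are congruent modulo $Q$ and define the same character of $U(\fg)^G$ are equal. Indeed, they are conjugate under the dot action of $W\ltimes pP$, hence of $W\ltimes pQ$, and both lie in the fundamental alcove.

\subsection{The hyperalgebra}

Let $\CU_A$ be the $A$-algebra generated by the divided powers $e_i^{(n)}$ and $f_i^{(n)}$, and let $\CU_A^\pm$ be its two halves. A \emph{module} is a module over $\CU_A$ or $\CU$ with a compatible weight decomposition. We denote by $\sigma$ the anti-involution that exchanges $e_i$ and $f_i$, and by $M^\star$ the corresponding graded dual of $M$.

By \cite{Gar78,Mit85}, $\CU^-_A$ has a basis of ordered monomials in the divided powers of the real root vectors and in the coefficients of the series $\exp(\sum_{m>0}\alpha_i^\vee(-m)y^m/m)$, $1\le i\le r$. These coefficients generate a polynomial algebra $\CH_A$. The basis also defines an integral form $\CU(\fm)$ for each of the subalgebras $\fm\subset\hfn^-$ that occur below.

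\begin{lemma}\label{lem-index}
We have
\[
\Delta\cdot\sum_\eta\len\bigl(\CU_A^-/U(\hfn_A^-)\bigr)_\eta\, e^\eta=\sum_{\alpha\in\hR^+}\sum_{n\ge1}\mult(\alpha)\,\nu_p(n)\,e^{-n\alpha}.
\]
\end{lemma}

\begin{proof}
Compare the basis above with the PBW basis. A real root vector $x$ gives the index $k!$ for the power $x^k$, and $\sum_k\nu_p(k!)y^k=(1-y)^{-1}\sum_n\nu_p(n)y^n$. The element $\alpha_i^\vee(-m)$ is $m$ times a generator of $\CH_A$ modulo decomposable elements. So the imaginary roots contribute $r\sum_{m,n}\nu_p(m)q^{mn}=r\sum_{m,n}\nu_p(n)q^{mn}$.
\end{proof}

\subsection{Weyl modules}

Let $\lambda$ be dominant. We denote by $V_A(\lambda)$ the $\CU_A$-lattice generated by a highest weight vector $v$ of the simple module in characteristic zero. The \emph{Weyl module} is $V(\lambda)=V_A(\lambda)\otimes_A\DK$. By \cite[Theorems 14.3.2 and 14.4.11]{Lus93},
\begin{equation}\label{eq-pres}
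V(\lambda)=\CU^-\Big/\sum_{i}\sum_{n>\lambda_i}\CU^-f_i^{(n)} .
\end{equation}
The Weyl--Kac formula reads
\[
\Delta\cdot\cha V(\lambda)=\sN_\lambda:=\sum_{w\in\hW}(-1)^{l(w)}e^{w(\lambda+\rho)-\rho}.
\]

The lattice $V_A(\lambda)$ carries a contravariant form with $(v,v)=1$. The quotient of $V(\lambda)$ by the radical of this form is the simple module $L(\lambda)$. We put
\[
J_\lambda=\sum_\eta\nu_p\bigl(\det V_A(\lambda)_\eta\bigr)e^\eta ,
\]
where $\det$ is the Gram determinant. This is the sum of the characters of the proper terms of the Jantzen filtration \cite[II.8.18]{Jan03}. So it is an integral combination of the characters of the composition factors of $V(\lambda)$.

\section{Restricted representations}

We now construct generators of the center over $A$ and let them act on modules of critical level.

\subsection{The Feigin--Frenkel center}

We identify the vacuum module with $U(t^{-1}\fg[t^{-1}])$ and give $x(-n)$ the degree $n$. In characteristic zero its $\fg[t]$-invariants at level $-h^\vee$ form a polynomial algebra $\fz$ with generators of degrees $d_j+n$, where $1\le j\le r$ and $n\ge0$ (see \cite{FF92,Fre07}). For the classical types, and for large $p$, the next lemma is contained in \cite{ATV23}.

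\begin{lemma}\label{lem-gens}
There are elements $S_1,\dots,S_r\in\fz\cap U(t^{-1}\fg_A[t^{-1}])$ of degrees $d_1,\dots,d_r$ with the following property. The part of $S_j$ of PBW degree $d_j$ is an element $P_j\in S(\fg_A)\cong S(\fg_A\otimes t^{-1})$, and the reductions of $P_1,\dots,P_r$ generate $S(\fg)^G$.
\end{lemma}

\begin{proof}
Fix a degree $d$. The elements of degree $d$ in $\fz\cap U(t^{-1}\fg_A[t^{-1}])$ form a saturated lattice. Its reduction has dimension $\dim\fz_d$ and is fixed by all root subgroups of $G(\DK[t])$. So its symbols form a space of dimension $\dim\fz_d$ of invariant functions of degree $d$ on the arcs of $\fg$.

As $G\times\Sigma\to\fg$ is smooth, it is dominant on jets of every order. Hence the invariant functions restrict injectively to the arcs of $\Sigma$. The functions on these arcs form a polynomial algebra with generators of degrees $d_j+n$. So every invariant function of degree $d$ is a symbol. We apply this to generators of $S(\fg)^G$ that are defined over $\mathbb F_p$, and lift.
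\end{proof}

Let $\ol S_j\in U(\fg)^G$ be the image of $S_j$ under $x(-n)\mapsto(-1)^nx$. It has the symbol $(-1)^{d_j}P_j$, so the $\ol S_j$ freely generate $U(\fg)^G$.

\subsection{The action of the center}

Fix an integral level $\ell\equiv-h^\vee$ modulo $p$. Let $\tU_A$ be the enveloping algebra of $[\hfg,\hfg]_A$ at level $\ell$, completed in each weight so that it acts on all modules whose weights are bounded above. It is torsion free and $\sigma$ extends to it. We consider $S_j$ as a vector in the vacuum module of level $\ell$ and write
\[
Y(S_j,u)=\sum_{n\in\DZ}S_{j,n}u^{-n-d_j}.
\]
Then $S_{j,n}\in\tU_A$ has weight $n\delta$. The fields are determined by
\begin{equation}\label{eq-normal}
Y(x(-k-1)S,u)=\partial_u^{(k)}x_+(u)\,Y(S,u)+Y(S,u)\,\partial_u^{(k)}x_-(u),
\end{equation}
where $x_+(u)=\sum_{n\ge0}x(-n-1)u^n$ and $x_-(u)=\sum_{n\ge0}x(n)u^{-n-1}$.

\begin{lemma}\label{lem-central}
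Let $a$ be one of the elements $S_{j,n}$ or $\sigma(S_{j,n})$. Then $[a,\tU_A]\subset p\tU_A$, and $a$ commutes with $\CU$ on each module over $\DK$ of level $\ell$ whose weights are bounded above.
\end{lemma}

\begin{proof}
It suffices to show that $\ad(x(m))^k(a)/k!\in p\tU_A$ for all real root vectors $x(m)$ and all $k\ge1$. This condition is stable under $\sigma$, so let $a=S_{j,n}$. We have $[x(m),Y(S,u)]=Y(x_uS,u)$ with $x_u=\sum_{i\ge0}\binom miu^{m-i}x(i)$. The operators $x_u^k/k!$ on the vacuum module are induced by the integral automorphism $\exp(\ad x_u)$. So their matrix entries are polynomials in the level and in $u^{\pm1}$ with coefficients in $A$. They annihilate $S_j$ at level $-h^\vee$. Hence at level $\ell$ they send $S_j$ to a multiple of $p$.
\end{proof}

We denote by $\CZ$ the polynomial algebra over $\DK$ in the variables $S_{j,-n}$, $n\ge1$, and by $\CZ_+$ its augmentation ideal. It acts on each critical Weyl module. The following is the modular version of the definition in \cite{AF12}.

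\begin{definition}
A module of critical level is \emph{restricted} if $S_{j,n}$ and $\sigma(S_{j,n})$ act on it by zero for all $j$ and all $n\ne0$. The \emph{restricted Weyl module} is $\ol V(\lambda)=V(\lambda)/\CZ_+V(\lambda)$.
\end{definition}

\subsection{A linkage principle}

\begin{lemma}\label{lem-link}
Suppose that $\fg$ is simply laced and that $\lambda$ is dominant of level $p-h$. Then each composition factor of $V(\lambda)$ is of the form $L(\lambda-n\delta)$.
\end{lemma}

\begin{proof}
Let $E$ be the $\fg$-module of top degree in a highest weight module. By \eqref{eq-normal}, $S_{j,0}$ acts on $E$ as the transpose of the action of $\ol S_j$ on $E^*$. By Lemma \ref{lem-central} it acts on $V(\lambda)$ by a scalar. So if $L(\eta)$ is a composition factor, then $\ol\eta$ and $\ol\lambda$ define the same character of $U(\fg)^G$. They are congruent modulo $Q$. They are small, because $\eta$ and $\lambda$ are dominant of level $p-h$. Hence $\ol\eta=\ol\lambda$.
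\end{proof}

\section{A polynomial algebra of endomorphisms}

In this section $\fg$ is arbitrary and $\lambda$ is a dominant critical weight. For $n\ge1$ we put
\[
\varepsilon_n=\begin{cases}
r-\#\{\alpha\in R\mid\langle\lambda+\rho,\alpha^\vee\rangle\equiv n \bmod p\},&\text{if }p\nmid n,\\
0,&\text{if }p\mid n.
\end{cases}
\]
Our aim is to find $\varepsilon_n$ elements of each degree $n$ in $\CZ$ that act algebraically independently on $V(\lambda)$.

\subsection{Gaudin operators}

Let $z_1,\dots,z_m\in\DK^\times$ be distinct. For each $i$ let $\CW_i$ be a finite dimensional module over $\fg\otimes\DK[t]/(t-z_i)^{N}$, for some $N$. Let $E$ be a finite dimensional $\fg$-module. We place $E^*$ at the point $t=0$ and put
\[
\CW=\CW_1\otimes\dots\otimes\CW_m,\qquad \CF=E^*\otimes\CW=\Hom(E,\CW).
\]
The rule $x(-k-1)\mapsto x\otimes(t-u)^{-k-1}$ defines a homomorphism from $U(t^{-1}\fg[t^{-1}])$ to the rational functions of $u$ with values in $\End\CF$. We write $\sS(u)$ for the image of $S$. Its poles lie in $\{0,z_1,\dots,z_m\}$.

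\begin{lemma}\label{lem-ward}
Let $X$ be a smooth module over the affine Lie algebra, and suppose that $E\subset X$ is a $\fg$-submodule that is annihilated by $t\fg[t]$. Let $\Phi\colon X\to\CW$ commute with $t^{-1}\fg[t^{-1}]$. Then
\[
\Phi\circ Y(S,u)|_E=\sS(u)\,(\Phi|_E),
\]
where the right hand side is expanded at $u=0$.
\end{lemma}

\begin{proof}
We use induction and \eqref{eq-normal}. The series $x_+(u)$ acts on $\CW$ as $x\otimes(t-u)^{-1}$. On $E$ we have $x_-(u)=x/u$, and precomposition with $x/u$ is the action of $x\otimes(t-u)^{-1}$ on $E^*$.
\end{proof}

If $X$ is induced from $E$ at the critical level, then every element of $\CF$ is of the form $\Phi|_E$. Since the $S_{j,n}$ act centrally on $X$, the Laurent coefficients of $\sS_1(u),\dots,\sS_r(u)$ commute with each other. We call them the \emph{Gaudin operators}. They commute with the diagonal action of $G$ whenever it is defined, as $S_j$ is $G$-invariant.

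\subsection{Clusters}

Let $\Pi\subset P$ be the set of dominant weights whose coordinates with respect to the fundamental weights have sum at most $h$.

\begin{definition}
The \emph{finite clusters} and the \emph{universal cluster} are the graded algebras
\[
\CW^{\mu,N}=\bigoplus_{l=0}^N\epsilon^l\End E(\mu)\quad(\mu\in\Pi,\ N\ge0),\qquad
\CW^{\univ}=\bigoplus_{l=0}^h\epsilon^l\,U(\fg)_{\le l},
\]
in which the higher powers of $\epsilon$ are set to zero. The group $G$ acts by conjugation. To \emph{place} a cluster at $z\in\DK^\times$ is to let $x\otimes f(t)$ act by
\[
y\mapsto f(z+\epsilon)\,xy-f(z)\,yx .
\]
\end{definition}

So a finite cluster consists of $E(\mu)$ at the point $z+\epsilon$ and of its dual at the point $z$. A dominant weight of a cluster has value at most $2bh$ on $\gamma^\vee$, hence it is small. Therefore a cluster is a semisimple $G$-module, and its invariants form the common generalized kernel of the $\ol S_j$. The invariants are central, and they are given by
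\[
\DK[\epsilon]/(\epsilon^{N+1})\quad\text{and}\quad
\CR^{\univ}=\DK[\epsilon,c_1,\dots,c_r]/(\text{degree}>h),
\]
respectively. Here $c_i=\epsilon^{d_i}\ol S_i$ has degree $d_i$.

Now let $\CW_1,\dots,\CW_m$ be clusters placed at $z_1,\dots,z_m$, and let $E$ be a $G$-module. Put $\CR=\bigotimes_i\CW_i^G$. Let $\pi\colon\CF\to E^*\otimes\CR$ be the projection onto the invariants in each cluster. Let $\CF^\circ\subset\CF$ be the common generalized kernel of the operators
\[
\Theta_{ij}=\Res_{u=z_i}(u-z_i)^{d_j-1}\sS_j(u)\,du .
\]
It is stable under $G$, under $\CR$ and under the Gaudin operators.

\begin{lemma}\label{lem-sector}
The map $\pi$ restricts to an isomorphism $\CF^\circ\to E^*\otimes\CR$ of $G$-modules and of $\CR$-modules.
\end{lemma}

\begin{proof}
Filter $\CF$ by the total degree in the variables $\epsilon$. On the associated graded space, $x\otimes f$ acts on $\CW_i$ as $f(z_i)\ad x$. So $\Theta_{ij}$ acts there as $\ol S_j$ on the factor $\CW_i$. Hence the associated graded space of $\CF^\circ$ is $E^*\otimes\CR$.
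\end{proof}

We apply this to $E=E(\ol\lambda)$. As $\End_GE^*=\DK$, the operator $\sS_j(u)$ acts on $\CF^\circ$ by a rational function $\chi_j(u)$ with values in $\CR$. The leading coefficients of $\sS_j(u)$ at $0$ and at $\infty$ are given by $\ol S_j$, acting on $E^*$ and diagonally on $\CF$, respectively. By Lemma \ref{lem-sector} it follows that
\begin{equation}\label{eq-ends}
u^{d_j}\chi_j(u)\ \text{is regular at $0$ and $\infty$, with values in $\DK\subset\CR$.}
\end{equation}
We define an algebra homomorphism $\chi\colon\CZ\to\CR$ by the expansion
\[
u^{d_j}\chi_j(u)=\mathrm{const}+\sum_{n\ge1}\chi(S_{j,-n})u^n .
\]

The construction is compatible with the following maps, because they commute with $G$ and with the currents:
\begin{itemize}
\item the truncations $\CW^{\mu,N}\to\CW^{\mu,N-1}$ and $\CW^\univ\to\DK$,
\item the inclusion $\DK\to\CW^{\mu,0}$,
\item the natural maps $\CW^\univ\to\CW^{\mu,h}$.
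\end{itemize}
In particular, passing to degree zero in one cluster has the same effect on $\chi$ as deleting this cluster. Also, $\chi(\CZ_+)$ has no component of degree zero.

\subsection{Finite clusters}

\begin{proposition}\label{prop-factor}
Suppose that all clusters are finite. Then $\chi(f)=0$ for each $f\in\CZ$ that annihilates $v\in V(\lambda)$.
\end{proposition}

\begin{proof}
The space $\CW$ is a tensor product of evaluation modules, so it is a $\CU^-$-module. Let $v^*\in E^*$ be the lowest weight vector that is dual to $v$, and let $\Psi\in\CF^\circ$ satisfy $\pi(\Psi)=v^*\otimes1$. Then $\Psi\colon E\to\CW$ commutes with $\CU(\fn^-)$ and shifts weights by $-\ol\lambda$.

Let $\DV$ be the module that is defined as in \eqref{eq-pres}, but without the relations for $i=0$. Then $\Psi$ extends to a $\CU^-$-linear map $\Phi\colon\DV\to\CW$. We have
\begin{equation}\label{eq-eigen}
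\Phi\circ Y(S_j,u)=\chi_j(u)\,\Phi .
\end{equation}
Indeed, both sides are $\CU^-$-linear by Lemma \ref{lem-central}, and they agree on $E$ by Lemma \ref{lem-ward}.

We show by induction on $n>\lambda_0$ that $\Phi(f_0^{(n)}v)=0$. Let $X$ be the quotient of $\DV$ by the sum of the spaces $\CU^-f_0^{(k)}v$ with $\lambda_0<k<n$. The commutation formula for $e_0^{(l)}f_0^{(k)}$ shows that this sum is a submodule and that $v'=f_0^{(n)}v$ is a highest weight vector in $X$. By induction, $\Phi$ factors over $X$. The space $E'=\CU(\fn^-)v'$ is a finite dimensional $G$-module, and $t\fg[t]$ annihilates it. Put $\Psi'=\Phi|_{E'}$. By Lemma \ref{lem-ward} and \eqref{eq-eigen} we have $\sS_j(u)\Psi'=\chi_j(u)\Psi'$. So $\Theta_{ij}$ acts on $\Psi'$ by a nilpotent element of $\CR$, which means that $\Psi'\in(E'^*\otimes\CW)^\circ$.

The map $\pi(\Psi')\colon E'\to\CR$ commutes with $\CU(\fn^-)$, which acts trivially on $\CR$. It vanishes on all weight spaces except that of weight $\ol\lambda$. But $E'$ is generated by $v'$, which has weight $\ol\lambda+n\theta$. So $\pi(\Psi')=0$, and Lemma \ref{lem-sector} gives $\Psi'=0$.

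By \eqref{eq-pres}, $\Phi$ therefore factors over $V(\lambda)$. If $fv=0$, then $\chi(f)\Psi(v)=0$. Projecting to $\CR$ we obtain $\chi(f)=0$.
\end{proof}

\subsection{The universal cluster}

We need a theorem of Frenkel and Gaitsgory \cite[Theorem 1, Lemma 2 and the character computation there]{FG07}. In characteristic zero, consider the module of level $-h^\vee$ that is induced from $E(\ol\lambda)$. The center acts on it through a graded polynomial algebra with Hilbert series
\begin{equation}\label{eq-FG}
\prod_{\alpha\in R^+}\bigl(1-q^{\langle\ol\lambda+\ol\rho,\alpha^\vee\rangle}\bigr)\Big/\prod_{n\ge1}(1-q^n)^r .
\end{equation}

\begin{proposition}\label{prop-response}
Place a single universal cluster at $z$. Then the coefficient of $c_i$ in $\chi(S_{j,-n})$ is $M_{ij}(n)z^{-n-d_i}$, where $M=(M_{ij})$ is a matrix of polynomials in $n$ that does not depend on $z$. There is a constant $C\neq0$ with
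\[
\det M(n)=C\,n^r\prod_{\alpha\in R}\bigl(n-\langle\lambda+\rho,\alpha^\vee\rangle\bigr).
\]
In particular, $M(n)$ has rank at least $\varepsilon_n$ for each $n\ge1$.
\end{proposition}

\begin{proof}
The dependence on $z$ follows by rescaling $t$, $u$ and $\epsilon$. So let $z=1$. The construction of $\chi$ also works over $\DQ_p$. The intersection of $\CF^\circ_{\DQ_p}$ with $\CF_A$ reduces into $\CF^\circ$, and it reduces onto $\CF^\circ$ because the dimensions agree. So $\chi$ is defined over $A$. It suffices to prove the formula over $\DQ_p$, with $M$ having entries in $A[n]$ and with $C\in A^\times$.

\emph{Step 1: the degree in $n$.} The current $x\otimes(t-u)^{-k-1}$ acts on the cluster as
\[
(1-u)^{-k-1}\ad x+\sum_{l\ge1}\binom{-k-1}{l}(1-u)^{-k-1-l}\epsilon^lx ,
\]
where $x$ acts by left multiplication in the sum. So the part of $\sS_j(u)$ that raises the degree by $l$ has a pole of order at most $d_j+l$ at $u=1$. Let $\Psi\in\CF^\circ$ satisfy $\pi(\Psi)=v^*\otimes1$. Then $\pi(\sS_j(u)\Psi)=v^*\otimes\chi_j(u)$, and the component of $\Psi$ of degree zero is $v^*\otimes 1$.

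Let $g_{ij}(u)$ be the coefficient of $c_i$ in $u^{d_j}\chi_j(u)$. By \eqref{eq-ends} it vanishes at $0$ and at $\infty$. By the pole estimate it is an $A$-linear combination of the functions $(1-u)^{-k}$ with $1\le k\le d_i+d_j$. The $n$-th Taylor coefficient of $(1-u)^{-k}$ is $\binom{n+k-1}{k-1}$, and $k\le 2h<p$. Hence $M_{ij}\in A[n]$ has degree at most $d_i+d_j-1$, and $M_{ij}(0)=0$.

Let $\gamma_{ij}$ be the coefficient of $(1-u)^{-d_i-d_j}$ in $g_{ij}$. It only receives contributions from the terms in which all currents act on $1\in\CW^\univ$. Each current raises the PBW degree by at most one, and $S_j$ has PBW degree $d_j$. If $d_i>d_j$, the resulting element of degree $d_i$ lies in $\epsilon\CR^\univ$, so $\gamma_{ij}=0$. If $d_i=d_j$, it is $\epsilon^{d_j}$ times an invariant with symbol $(-1)^{d_j}P_j$, so $\gamma_{ij}=\delta_{ij}$. Therefore $\det M(n)$ has degree $\sum_j(2d_j-1)=r+|R|$ and leading coefficient $C=\prod_j(2d_j-1)!^{-1}\in A^\times$. It is divisible by $n^r$.

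\emph{Step 2: the dependence on $\lambda$.} Replace $E^*$ by the left regular module $U(\fg_{\DQ_p})$. Lemma \ref{lem-sector} and its proof remain valid. The Gaudin operators now act on $\CF^\circ\cong U(\fg_{\DQ_p})\otimes\CR^\univ$ and commute with left and right multiplication. So they act by central elements. We recover $\chi$ by letting these elements act on $E^*$. Hence the coefficients of $M_{ij}$ are $W$-invariant polynomials in $\xi=\ol\lambda+\ol\rho$.

\emph{Step 3: the zeros.} Let $\ol\lambda$ be any dominant weight, let $\alpha\in R^+$, and put $n=\langle\xi,\alpha^\vee\rangle$. By Lemma \ref{lem-ward}, $\chi$ factors through the algebra with Hilbert series \eqref{eq-FG}. This algebra has fewer than $r$ generators of degree $n$. So a non-trivial linear combination of $S_{1,-n},\dots,S_{r,-n}$ agrees in it with an element of $\CZ_+^2$. The coefficient of $c_i$ vanishes on $\chi(\CZ_+^2)$. Hence $M(n)$ is singular.

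By Zariski density, $\det M$ is divisible by $n-\langle\xi,\alpha^\vee\rangle$ as a polynomial in $n$ and $\xi$. By $W$-invariance this holds for all $\alpha\in R$. Comparing with Step 1 we obtain the formula.

Finally, the corank of a polynomial matrix at a point is at most the order of vanishing of its determinant at that point.
\end{proof}

\subsection{Algebraic independence}

For each $n$ we choose a set $I_n\subset\{1,\dots,r\}$ with $\max(\varepsilon_n,0)$ elements such that the columns of $M(n)$ indexed by $I_n$ are linearly independent. Let $a_1,a_2,\dots$ be an enumeration of the elements $S_{j,-n}$ with $n\ge1$ and $j\in I_n$. We write $\DK[a]\subset\CZ$ for the algebra that they generate.

\begin{theorem}\label{thm-indep}
Let $\lambda$ be a dominant critical weight. Then the map $\DK[a]\to V(\lambda)$, $f\mapsto fv$, is injective.
\end{theorem}

\begin{proof}
Consider a configuration of finite clusters. Letting the orders $N$ tend to infinity we obtain a homomorphism $\chi\colon\CZ\to\DK[[\epsilon_1,\dots,\epsilon_m]]$. Let $I\subset\DK[a]$ be the intersection of the kernels of all these homomorphisms. This is a radical ideal. By Proposition \ref{prop-factor} it suffices to show that $I=0$.

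Let $f\in I$, and fix a configuration with character $\chi$. We add a universal cluster at a further point $z$ and obtain
\[
\chi'\colon\CZ\to\CR^\univ[[\epsilon_1,\dots,\epsilon_m]].
\]
Under the map $\CW^\univ\to\CW^{\mu,h}$ this becomes the character of a configuration of finite clusters. So the image of $\chi'(f)$ vanishes for each $\mu\in\Pi$. An element of $U(\fg)^G_{\le h}$ acts on $E(\mu)$ by a polynomial in $\mu$ of degree at most $h$. As $h<p$, such a polynomial is determined by its values on $\Pi$. Hence $\CR^\univ\to\prod_{\mu\in\Pi}\DK[\epsilon]/(\epsilon^{h+1})$ is injective, and $\chi'(f)=0$.

The coefficient of $c_i$ in $\chi'$ is a derivation $\partial_{i,z}\colon\CZ\to\DK[[\epsilon_1,\dots,\epsilon_m]]$ along $\chi$. So
\begin{equation}\label{eq-chain}
\sum_k\chi\Bigl(\frac{\partial f}{\partial a_k}\Bigr)\,\partial_{i,z}(a_k)=0\qquad\text{for all $i$ and all }z\notin\{0,z_1,\dots,z_m\}.
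\end{equation}
Only finitely many $k$ occur here. The constant term of $\partial_{i,z}(S_{j,-n})$ is $M_{ij}(n)z^{-n-d_i}$. The functions $z\mapsto z^{-n}$ are linearly independent on an infinite set. So by the choice of the $I_n$, the matrix $(\partial_{i,z}(a_k))$ with rows $(i,z)$ and columns $k$ has a maximal minor with non-zero constant term. Now \eqref{eq-chain} gives $\chi(\partial f/\partial a_k)=0$ for all $k$. Hence $I$ is stable under partial derivatives.

Suppose that $I\ne0$, and let $f\in I$ be a non-zero polynomial of minimal degree. It is not constant, and all its partial derivatives vanish. So $f=g^p$, and $g\in I$ because $I$ is radical. This contradicts the minimality of $f$.
\end{proof}

We put $m_\lambda(q)=\prod_{n\ge1}(1-q^n)^{-\max(\varepsilon_n,0)}$. This is the Hilbert series of $\DK[a]$.

\begin{corollary}\label{cor-lower}
Let $(x_s)$ be a family of weight vectors in $V(\lambda)$ that maps to a basis of $L(\lambda)$. Then the $x_s$ are linearly independent over $\DK[a]$. Moreover, $[V(\lambda):L(\lambda-n\delta)]$ is at least the coefficient of $q^n$ in $m_\lambda(q)$. In particular, every critical Weyl module has infinite length.
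\end{corollary}

\begin{proof}
Let $\sum_sf_sx_s=0$ be a non-trivial homogeneous relation. The weights of the $x_s$ that occur differ by multiples of $\delta$. Let $x_{s_0}$ be one of lowest weight. The contravariant form on $L(\lambda)$ is non-degenerate. So there is a homogeneous $y\in\CU^+$ with $yx_{s_0}=v$ that annihilates the other $x_s$ of the same weight. It annihilates those of higher weight as well. Hence $f_{s_0}v=0$, contrary to Theorem \ref{thm-indep}.

The vectors $fv$ with $f\in\DK[a]$ homogeneous are highest weight vectors, which gives the bound. Finally, $\varepsilon_1+\dots+\varepsilon_{p-1}\ge r(p-1-h)>0$.
\end{proof}

\section{The determinant of the contravariant form}

From now on \emph{$\fg$ is simply laced and $\lambda$ is dominant of level $p-h$}. We put $\xi=\lambda+\rho$. Then $0<(\xi,\alpha)<p$ for all $\alpha\in R^+$, so $p\nmid(\xi,\alpha)$ for every real root $\alpha$. In this section we compute $J_\lambda$.

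\subsection{An $\Ext$-vanishing result}

For $w\in\hW$ and a dominant weight $\mu$ we denote by $v_{w\mu}\in V(\mu)$ the extremal vector of weight $w\mu$. The thick and the thin Demazure modules are
\[
V^w(\mu)=\CU^-v_{w\mu},\qquad V_w(\mu)=\CU^+v_{w\mu}.
\]
We use the following results.

\begin{enumerate}
\item[(D1)] Both modules are spanned by subsets of the global basis, so their characters are the same as in characteristic zero. Let $s_iw>w$. Then $V^w(\mu)\supset V^{s_iw}(\mu)$ and $V_{s_iw}(\mu)\supset V_w(\mu)$. In both cases the larger module is stable under the group $SL_2$ attached to $i$. Each of its $i$-strings is either contained in the smaller module, or meets it exactly in its lowest element (thick case) or in its highest element (thin case). See \cite[Sections 3 and 4]{Kas93} and \cite[Section 8]{Kas94}.
\item[(D2)] The span of the $i$-strings of length at least $n$ is an $SL_2$-submodule of $V(\mu)$. In the subquotients of this filtration each string spans a Weyl module for $SL_2$. See \cite[Section 27.1]{Lus93}.
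\item[(D3)] In characteristic zero, the annihilator of $v_{w\mu}$ in $U(\hfn^+)$ is generated by the imaginary root vectors and the powers $e_\alpha^{k_\alpha+1}$, where $\alpha\in\hR^{+,\re}$ and $k_\alpha=\max(0,-(w\mu,\alpha))$. This is due to Mathieu; see \cite[Section 2.3]{FL07}.
\end{enumerate}

We write $\Ext$ for extensions of weight graded $\CU^-$-modules.

\begin{proposition}\label{prop-ext}
Let $\mu=\lambda-N\delta$ with $N\ge1$. Then $\Ext^k(V(\lambda),\DK_\mu)=0$ for all $k$. Equivalently, $\Tor_k^{\CU^-}(\DK,V(\lambda))_\mu=0$ for all $k$.
\end{proposition}

\begin{proof}
Put $X_w=V^w(\lambda)$ and $Y_w=V_w(\mu)^\star$. Then $X_1=V(\lambda)$ and $Y_1=\DK_\mu$.

\emph{Step 1: $\Ext^\bullet(X_w,Y_w)$ does not depend on $w$.} Let $w'=s_iw>w$, and let $B$ be the negative Borel subgroup of the Levi subgroup of semisimple rank one attached to $i$. We have $\CU^-=\CN\otimes\CU(\DK f_i)$, where $\CN$ belongs to the nilradical of the parabolic subalgebra. The adjoint action makes $\CN$ an $SL_2$-module. Let $\CN_+$ be its augmentation ideal. The bar resolution for $\CN$ gives a spectral sequence
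\begin{equation}\label{eq-ss}
\Ext^k_B(\CN_+^{\otimes j}\otimes X,Y)\ \Rightarrow\ \Ext^{j+k}(X,Y).
\end{equation}
For our modules only finitely many weights contribute to it.

By (D1) and (D2), the $B$-module $X_w/X_{w'}$ has a filtration by quotients of Weyl modules for $SL_2$ by their lowest weight lines. Such a quotient has no $B$-extensions of any degree with an $SL_2$-module in the second argument, by Kempf's vanishing theorem \cite[II.4.5--4.7]{Jan03}. As $Y_{w'}$ is an $SL_2$-module, \eqref{eq-ss} gives $\Ext^\bullet(X_w/X_{w'},Y_{w'})=0$.

Dually, the kernel of $Y_{w'}\to Y_w$ is filtered by kernels of the projections of dual Weyl modules onto their highest weight lines. As $X_w$ is an $SL_2$-module, it has no extensions with this kernel. Hence
\[
\Ext^\bullet(X_w,Y_w)\cong\Ext^\bullet(X_w,Y_{w'})\cong\Ext^\bullet(X_{w'},Y_{w'}).
\]

\emph{Step 2: a large translation.} The weights of $X_w$ are at most $w\lambda$, and those of $Y_w$ are at least $w\mu=w\lambda-N\delta$. So the bar complex for $\Ext^\bullet(X_w,Y_w)$ only involves the weights between $w\mu$ and $w\lambda$. We call these the relevant weights.

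Let $w$ be the translation by a large multiple of a regular dominant element of $Q$. The level is positive. So for each real root $0<\alpha\le N\delta$ the number $(w\lambda,\alpha)=(w\mu,\alpha)$ is arbitrarily large in absolute value, and it is positive if and only if $\ol\alpha\in R^+$. Put $\fm=\hfn^-\cap(\fh\oplus\fn^-)[t,t^{-1}]$.

In the relevant weights, $V_w(\mu)$ is a quotient of the module induced from the trivial module of $\sigma\CU(\fm)$. By (D1) and (D3) the two have the same dimensions there. So in these weights $Y_w$ is coinduced from the $\CU(\fm)$-module $\DK_{w\mu}$, and
\[
\Ext^\bullet(X_w,Y_w)\cong\Ext^\bullet_{\CU(\fm)}(X_w,\DK_{w\mu}).
\]

In the relevant weights we also have $X_w=\CU(\fm)v_{w\lambda}$. The $\fh$-weights of $\CU(\fm)$ are sums of negative roots, the part of $\fh$-weight zero is $\CH$, and $\ol{w\mu}=\ol{w\lambda}$. So the bar complex for the right hand side coincides with the one for $\Ext^\bullet_\CH(\CH v_{w\lambda},\DK_{w\mu})$. In characteristic zero $\CH v_{w\lambda}$ is a Fock module of non-zero level, hence free over $\CH$. By (D1) it has the same dimensions over $\DK$ in the relevant weights, so it is free in these weights. As $w\mu\ne w\lambda$, all extension groups vanish.
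\end{proof}

\subsection{A determinant formula}

\begin{proposition}\label{prop-det}
We have $J_\lambda=d(q)\cha V(\lambda)$, where
\[
d(q)=\sum_{s\ge1}\sum_{k\ge1}\varepsilon_s\,(1+\nu_p(k))\,q^{ks}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem-link}, both $J_\lambda$ and $\cha V(\lambda)$ are products of $\cha L(\lambda)$ with power series in $q$. So $J_\lambda=d'(q)\cha V(\lambda)$ for a power series $d'$ without constant term. Fix $N\ge1$ and put $\mu=\lambda-N\delta$. The coefficient of $q^N$ in $d'$ is $[\Delta J_\lambda]_\mu$, because $\Delta J_\lambda=d'\sN_\lambda$. We put
\[
\Sigma_0=\sum_{\alpha\in\hR^+}\sum_{n\ge1}\mult(\alpha)e^{-n\alpha},\qquad
\Sigma_1=\sum_{\alpha\in\hR^+}\sum_{n\ge1}\mult(\alpha)\nu_p(n)e^{-n\alpha}.
\]

\emph{Step 1: the Laplace operator.} Let $C_i=(\Lambda^i\hfn_A^-\otimes V_A(\lambda))_\mu$ be the Chevalley--Eilenberg complex, with differential $\partial$ and homology $H_i$. The form $(x,\sigma y)$ on $\hfn^-_A$ is unimodular, as $p\nmid|P/Q|$. Together with the contravariant form it defines a form on each $C_i$, and
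\[
\sum_i(-1)^i\nu_p(\det C_i)=[\Delta J_\lambda]_\mu .
\]
By \cite{GL76} (see \cite[Theorem 3.4.2]{Kum02}), $\partial\partial^*+\partial^*\partial$ acts on $C_i\otimes\DQ_p$ by the scalar $\frac12(|\lambda+\rho|^2-|\mu+\rho|^2)=Np$. So the $H_i$ have finite length, the form is non-degenerate on the cycles $Z_i$, and $\partial$ multiplies the form on $Z_i^\perp$ by $Np$. Let $\beta_i$ be the rank of $\partial$ on $C_i$. Then
\[
\nu_p(\det C_i)=\nu_p(\det Z_i)+\nu_p(\det Z_{i-1})+2\len H_{i-1}-\beta_i\,\nu_p(Np).
\]
From $\operatorname{rk}C_i=\beta_i+\beta_{i+1}$ we get $\sum_i(-1)^i\beta_i=\sum_i(-1)^ii\operatorname{rk}C_i=-[\sN_\lambda\Sigma_0]_\mu$. Hence
\begin{equation}\label{eq-laplace}
[\Delta J_\lambda]_\mu=\nu_p(Np)\,[\sN_\lambda\Sigma_0]_\mu-2\sum_i(-1)^i\len H_i .
\end{equation}

\emph{Step 2: the torsion.} Choose a minimal graded free resolution $\CU_A^-\otimes T_\bullet$ of $V_A(\lambda)$ over $\CU_A^-$. Then $\sum_j(-1)^j\cha T_j=\sN_\lambda$, and $T_{\bullet,\mu}=0$ by Proposition \ref{prop-ext}. Let $K_\bullet$ be the Chevalley--Eilenberg complex of the $\hfn_A^-$-module $\CU_A^-$. Then $C_\bullet$ is quasi-isomorphic to a complex with a finite filtration whose subquotients are $K_{\bullet,\mu-\eta}\otimes T_{\bullet,\eta}$, $\eta>\mu$.

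The complex for the submodule $U(\hfn_A^-)$ is acyclic in non-zero weights. So in these weights the homology of $K_\bullet$ has finite length, and by Lemma \ref{lem-index} the alternating sum of the lengths is given by $\Sigma_1$. Therefore
\[
\sum_i(-1)^i\len H_i=[\sN_\lambda\Sigma_1]_\mu .
\]

\emph{Step 3: evaluation.} By \eqref{eq-laplace}, $[\Delta J_\lambda]_\mu$ is the sum of the numbers
\[
(-1)^{l(w)}\mult(\alpha)\bigl(\nu_p(Np)-2\nu_p(n)\bigr)
\]
over all $w\in\hW$, $\alpha\in\hR^+$ and $n\ge1$ with $w\xi=\xi-N\delta+n\alpha$.

If $\alpha=m\delta$, then $w=1$ and $mn=N$. These terms add up to
\[
r\sum_{mn=N}\bigl(1+\nu_p(m)-\nu_p(n)\bigr)=r\sum_{mn=N}1=r\sum_{ks=N,\ p\nmid s}(1+\nu_p(k)).
\]

Let $\alpha$ be real, and put $n'=n+(\xi,\alpha)>n$. The weights $\xi$ and $\xi-N\delta+n\alpha$ have the same norm if and only if $nn'=Np$. Suppose that this holds. As $p\nmid(\xi,\alpha)$, we have $\{n,n'\}=\{pk,s\}$ with $ks=N$ and $p\nmid s$. If $n=pk$, then $\xi-N\delta+n\alpha$ is the translate of $\xi$ by $k\ol\alpha$, and the sign is $+1$. If $n'=pk$, then $s_\alpha(\xi-N\delta+n\alpha)=\xi-N\delta-n'\alpha$ is a translate of $\xi$, and the sign is $-1$. Since $\nu_p(Np)-2\nu_p(n)=\nu_p(n')-\nu_p(n)$, the contribution is $-(1+\nu_p(k))$ in both cases.

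For given $k$ and $s$, the roots that occur are the real roots with $(\xi,\alpha)=|pk-s|$. Their number equals the number of $\ol\alpha\in R$ with $(\xi,\ol\alpha)\equiv s$ modulo $p$, which is $r-\varepsilon_s$. Altogether we obtain $\sum_{ks=N}\varepsilon_s(1+\nu_p(k))$.
\end{proof}

\section{The character formula and the restricted block decomposition}

We now compare the results of the last two sections and prove the main theorem.

\begin{theorem}\label{thm-main}
Suppose that $\fg$ is simply laced, that $p\ge(2b+1)h$, and that $\lambda$ is dominant of level $p-h$.
\begin{enumerate}
\item The composition factors of $V(\lambda)$ are of the form $L(\lambda-n\delta)$, and
\[
\sum_{n\ge0}[V(\lambda):L(\lambda-n\delta)]\,q^n=\prod_{n\ge1}(1-q^n)^{-\varepsilon_n}.
\]
\item The character of $L(\lambda)$ is given by \eqref{eq-main}.
\item The module $V(\lambda)$ is free over $\DK[a]$, and
\[
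\DK[a]=\bigoplus_{n\ge0}\Hom_\CU(V(\lambda-n\delta),V(\lambda)).
\]
The restricted Weyl module $\ol V(\lambda)$ is simple.
\end{enumerate}
\end{theorem}

For example, if $\ol\lambda=0$, then $\varepsilon_n$ is the number of $j$ such that the residue of $n$ modulo $p$ lies between $d_j$ and $p-d_j$. For $\fg=\mathfrak{sl}_2$ the product in (1) is then Gordon's product $\prod_{n\not\equiv0,\pm1}(1-q^n)^{-1}$.

\subsection{The exponents}

\begin{lemma}\label{lem-pos}
We have $\varepsilon_n\ge0$ for all $n$.
\end{lemma}

\begin{proof}
Let $p\nmid n$, and consider the roots $\alpha\in R$ with $(\xi,\alpha)\equiv n$ modulo $p$. The difference of two of them is not a root, so their mutual inner products are non-positive. If they were linearly dependent, then some of them would form an affine Dynkin diagram. This would give a relation $\sum k_\alpha\alpha=0$ in which $\sum k_\alpha$ is the Coxeter number of a root subsystem. So $0<\sum k_\alpha\le h<p$, and pairing with $\xi$ would give $p\mid n$. Hence there are at most $r$ such roots.
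\end{proof}

\subsection{A divisibility property}

We now consider $a_1,a_2,\dots$ as elements of $\tU_A$. For a multi-index $k$ we write $a^k=a_1^{k_1}a_2^{k_2}\cdots$, $|k|=\sum k_i$ and $k!=\prod k_i!$.

\begin{lemma}\label{lem-div}
For $x,y\in V_A(\lambda)$ and multi-indices $k,l$ we have $(a^kx,a^ly)\in p^{|k|}\,l!\,A$.
\end{lemma}

\begin{proof}
The element $\sigma(a_i)$ annihilates $v$ and commutes with $\CU^-$ modulo $p$. So $b_i=\sigma(a_i)/p$ preserves $V_A(\lambda)$. Let $\CB\subset\tU_A[1/p]$ be the algebra generated by $\tU_A$ and the $b_i$. It preserves $V_A(\lambda)$ as well.

By Lemma \ref{lem-central}, for $n\ge1$ the operator $\ad(a_i)^n$ maps $\tU_A$ into $p^n\tU_A$ and $b_j$ into $p^{n-1}\tU_A$. As $n!$ divides $p^{n-1}$ in $A$, the Leibniz rule shows that $\ad(a_i)^n/n!$ preserves $\CB$. Hence
\[
\CB\,\frac{a^l}{l!}\subset\sum_m\frac{a^m}{m!}\,\CB .
\]
Now $(a^kx,a^ly)=p^{|k|}\,l!\,(x,B\,\frac{a^l}{l!}\,y)$, where $B$ is a product of the $b_i$. For each $y'\in V_A(\lambda)$ we have $(x,a^my')/m!\in (p^{|m|}/m!)A\subset A$. The claim follows.
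\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Lemma \ref{lem-link} we have $\cha V(\lambda)=m(q)\cha L(\lambda)$, where $m(q)$ is the left hand side in (1). By Lemma \ref{lem-pos} the right hand side is $m_\lambda(q)$. Suppose that the two series agree in degrees less than $N$. Let $g$ be the coefficient of $q^N$ in $m-m_\lambda$, and put $\mu=\lambda-N\delta$. We show that $g=0$.

Choose weight vectors $x_s\in V_A(\lambda)$ that map to a basis of $L(\lambda)$. By Corollary \ref{cor-lower}, the vectors $a^kx_s$ of weight $\mu$ are linearly independent modulo $p$. Their number is $\dim V(\lambda)_\mu-g$, so $g\ge0$. We complete them to a basis of $V_A(\lambda)_\mu$ by vectors $y_1,\dots,y_g$. We may assume that each $y_i$ reduces into the radical of the form, since the $x_s$ of weight $\mu$ span $L(\lambda)_\mu$.

Consider the Gram matrix of this basis. Divide the row of $a^kx_s$ by $p^{|k|}$, the column of $a^lx_s$ by $l!$, and the row of $y_i$ by $p$. We claim that the resulting matrix is integral. For the rows of the $a^kx_s$ this is Lemma \ref{lem-div}. In the row of $y_i$, the entries $(y_i,y_j)$ and $(y_i,x_s)$ are divisible by $p$. For $l\neq0$ the entry $(y_i,a^lx_s)$ is divisible by $p^{|l|}$, hence by $p\cdot l!$. This proves the claim, and so
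\[
[J_\lambda]_\mu\ge g+\sum_{(k,s)}\bigl(|k|+\nu_p(k!)\bigr),
\]
where the sum runs over the vectors $a^kx_s$ of weight $\mu$.

For a single generator of degree $n$ we have
\[
\sum_{k\ge0}\bigl(k+\nu_p(k!)\bigr)q^{kn}=\frac1{1-q^n}\sum_{k\ge1}(1+\nu_p(k))q^{kn}.
\]
So the sum above equals $[d(q)\,m_\lambda(q)\cha L(\lambda)]_\mu$. On the other hand, Proposition \ref{prop-det} gives $[J_\lambda]_\mu=[d(q)\,m(q)\cha L(\lambda)]_\mu$. These two numbers are equal, because $d$ has no constant term and $m\equiv m_\lambda$ modulo $q^N$. Hence $g=0$, and (1) follows by induction on $N$.

For $p\nmid n$ there are $r-\varepsilon_n$ positive roots $\alpha$ with $(\xi,\alpha)=n$, and they are real. For $p\mid n$ the only such root is $(n/p)\delta$, which has multiplicity $r$. Therefore
\[
\prod_{n\ge1}(1-q^n)^{\varepsilon_n}=\prod_{n\ge1}(1-q^n)^r\Big/\prod_{\alpha\in\hR^+}\bigl(1-q^{(\xi,\alpha)}\bigr)^{\mult\alpha}.
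\]
Multiplying this with the Weyl--Kac formula gives (2).

By (1) and Corollary \ref{cor-lower}, the $x_s$ form a basis of $V(\lambda)$ over $\DK[a]$. So $V(\lambda)/(a_1,a_2,\dots)V(\lambda)$ has the same character as $L(\lambda)$. It surjects onto $\ol V(\lambda)$, which surjects onto $L(\lambda)$. Hence $\ol V(\lambda)=L(\lambda)$. Finally, the dimension of $\Hom_\CU(V(\lambda-n\delta),V(\lambda))$ is at most $[V(\lambda):L(\lambda-n\delta)]$, which is the dimension of $\DK[a]$ in degree $n$. This proves (3).
\end{proof}

\subsection{The restricted block decomposition}

In this last statement we consider modules with finite dimensional weight spaces whose weights are bounded above by finitely many weights.

\begin{corollary}
Suppose that $\fg$ is simply laced and that $p\ge(2b+1)h$. Then every restricted integrable module of level $p-h$ is a direct sum of simple modules $L(\lambda)$.
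\end{corollary}

\begin{proof}
Let $X$ be such a module and let $\lambda$ be a maximal weight of $X$. By \eqref{eq-pres}, the submodule generated by $X_\lambda$ is a quotient of $V(\lambda)\otimes X_\lambda$. It is restricted, so it is isomorphic to $L(\lambda)\otimes X_\lambda$ by Theorem \ref{thm-main}. The dual $X^\star$ is restricted as well. The same argument for $X^\star$ yields a surjection $X\to L(\lambda)\otimes X_\lambda$ that is the identity on $X_\lambda$. So $L(\lambda)\otimes X_\lambda$ is a direct summand of $X$. We repeat this with a complement, taking the weights in the order of their depth. Each weight space is exhausted after finitely many steps.
\end{proof}

\end{document}
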